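\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Id}{\mathbb I}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\fm}{\mathfrak m}
\newcommand{\dif}{\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks

\begin{document}

\title[Growth of the kinetic Aleksandrov exponent]
{Growth of the Kinetic Aleksandrov Exponent with the Dimension}
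\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the critical Lebesgue exponent in the Aleksandrov maximum principle for
nondivergence kinetic equations on $\R^{1+2d}$ with measurable coefficients.
For every fixed ellipticity ratio we prove that it is exactly of order $d$.
Uniformly over all ratios we prove that it is at most $N_0\,d\log(2d)$, with $N_0$
an absolute constant. This matches the known lower bound $4d$ up to a logarithm.
The second result follows from an affine invariant occupation estimate for
integrated martingales, which needs no ellipticity and whose constant does not
depend on the dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $V$ be a continuous $\R^d$-valued local martingale whose bracket is absolutely
continuous, and set
\begin{equation}\label{proc}
Z_t=(X_t,V_t),\qquad \dif X_t=V_t\,\dif t,\qquad \dif\langle V\rangle_t=A_t\,\dif t .
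\end{equation}
We call $Z$ a \emph{kinetic process} with covariance $A$. Here $A$ is any
predictable process of nonnegative symmetric matrices. The corresponding
differential operator is
\[
\cL u:=\partial_tu+v\cdot\nabla_xu-\tr\big(A(t,x,v)\nabla_v^2u\big),
\]
where $A$ is only measurable. On the cylinder $\mathcal Q=(-1,0)\times B_1\times B_1$
we consider the Aleksandrov estimate
\begin{equation}\label{abp}
\sup_{\mathcal Q}u\le\sup_{\partial_k\mathcal Q}u^++C\|(\cL u)^+\|_{L^p(\mathcal Q)},
\end{equation}
where $\partial_k\mathcal Q$ is the set of points of $\overline{\mathcal Q}$ at which
$t=-1$, or $|v|=1$, or $|x|=1$ and $v\cdot x\le0$. Denote by $p(d,\kappa)$ the
infimum of those $p$ for which \eqref{abp} holds, with $C=C(d,p,\lambda,\Lambda)$,
whenever $\lambda\Id\le A\le\Lambda\Id$ and $\Lambda/\lambda\le\kappa$. Put
\[
p_*(d):=\sup_{\kappa\ge1}p(d,\kappa).
\]

For parabolic equations the analogue of \eqref{abp} holds with $p=d+1$ for every
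ratio, by the work of Krylov \cite{Kr76} and Tso \cite{Tso}; its probabilistic form
is Krylov's estimate \cite{Kr80}. The sharp exponents of the elliptic theory were
found by Chen, Trudinger and Wang \cite{CTW}. The classical proofs compute the
Jacobian of a gradient map. This is not available for $\cL$, which gives no
control of second derivatives in $x$.

The kinetic Krylov--Safonov problem was posed in Silvestre's survey \cite{Si}.
Abedin and Tralli \cite{AT} had treated coefficients that are continuous or satisfy
a Cordes--Landis condition, and Zhu \cite{Zhu} treated the stationary equation for
$d=1$. The finiteness of $p(d,\kappa)$ was proved by Hao and Zhang \cite{HZ} and by
Loher, Mooney, Mouhot, Niebel, Silvestre and Zhu \cite{Six}. As pointed out by
Loher, Mooney and Mouhot \cite[Sections 1.3 and 1.4]{LMM}, the thresholds given by
these proofs tend to infinity with $\kappa$. The paper \cite{LMM} obtains the
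optimal thresholds that are independent of $\kappa$ in two special cases: $2d+1$
for $A=A(t,v)$, and $4$ for $d=1$ and $A=A(x,v)$. For general coefficients it
records the lower bounds
\begin{equation}\label{lower}
p(d,\kappa)\ge2d+1,\qquad p_*(d)\ge4d
\end{equation}
\cite[Section 1.5]{LMM}, and it conjectures that $p_*(d)=4d$
\cite[Conjecture 1.3(c)]{LMM}. The conjecture predicts in particular that the
critical exponent grows only linearly with the dimension.

Our purpose is to determine this rate of growth. We prove in Theorem \ref{thm:abp}
that
\begin{equation}\label{growth}
p(d,\kappa)\le N(\kappa)\,d,\qquad p_*(d)\le N_0\,d\log(2d),
\end{equation}
where $N(\kappa)$ depends only on $\kappa$ and $N_0$ is absolute. Together with
\eqref{lower}, this shows that $p(d,\kappa)$ is exactly of order $d$ for each
$\kappa$, and that $p_*(d)=d^{1+o(1)}$. The second bound comes from the following
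inequality, proved in Theorem \ref{thm:main} for all kinetic processes and all
$p\ge N_0d\log(2d)$:
\begin{equation}\label{intro}
\E\int_0^1(\det A_t)^{\frac1{2d}}F(t,Z_t)\,\dif t
\le C\,\E\Big[\Big(\det\int_0^1A_t\,\dif t\Big)^{\frac1{2d}-\frac1p}\Big]\|F\|_p .
\end{equation}
The constant $C$ is absolute, and no upper or lower bound on $A$ is assumed.
We do not determine the exact value of $p_*(d)$, and we do not know whether the
logarithm in \eqref{growth} can be removed.

The proof has three parts. First we fix a terminal time $\tau$ and freeze the
covariance at an adapted matrix $B_k$ on each scale $\tau-t\approx\e^{-k}$.
We then integrate, over all possible endpoints, the Girsanov densities of the
corresponding kinetic bridges. This bounds the law of $Z_\tau$ in terms of a sum
of freezing errors. Each error involves only time averages of $A-B_k$, and it is
quadratic in the small eigenvalues and linear in the large ones. Next we build
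$B_k$ from moving averages of $A$ over windows that are $\e^J$ times longer than
the current scale. By the concavity of $(\det A)^{1/2d}$, the total error is
$O(dJ)$ for most $\tau$. One can take $J$ of order $\log(2d)$ in general, and
independent of $d$ when the ellipticity ratio is fixed. Finally, a stopping
argument in time shows that the exceptional times, and the times at which the
averaged covariance degenerates, contribute only a small multiple of the best
constant in \eqref{intro}. They can therefore be absorbed.

Several ideas here are borrowed. Integrating exponential martingales over a
parameter is the method of mixtures; see \cite{PKL}. Girsanov's theorem is used to
compare a process with a Gaussian by Lehec \cite{Le}, and by Eldan, Mikulincer and
Zhai \cite{EMZ}, who bound the error by the fluctuation of the covariance.
Kinetic Gaussian kernels are used to estimate occupation measures in \cite{HZ}.
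Lemma \ref{lem:tele} resembles the ``be the leader'' argument of online learning
\cite{KV}, and the last step is a Calder\'on--Zygmund argument in the spirit of
Gehring \cite{Ge}. The upper bounds \eqref{growth} do not depend on any earlier
Aleksandrov or Harnack estimate.

Section 2 collects matrix inequalities and a bound for moving averages. Section 3
contains the estimate at a fixed time, and Section 4 uses it to show that small
sets are rarely approached. The occupation estimates are proved in Section 5 and
applied to \eqref{abp} in Section 6.

We use the following notation. The letter $C$ and the symbol $\lesssim$ refer to
absolute constants; in particular \emph{they do not depend on $d$}. Dependence on
parameters is shown by subscripts. For a matrix, $\|\cdot\|$, $|\cdot|$ and
$\|\cdot\|_1$ are the operator, Hilbert--Schmidt and trace norms. For a set,
$|\cdot|$ is Lebesgue measure. We write $\|F\|_p$ for the norm of
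$L^p(\R^{1+2d})$. By conditioning on $\cF_0$ we may always assume that $Z_0$ is
deterministic. Estimates valid for a class of kinetic processes are applied after
stopping times by passing to regular conditional laws on path space.

\section{Preliminaries}

\subsection{Three measures of deviation for matrices}
For a symmetric matrix $\Delta$ with eigenvalues $x_i$, let
\[
\cN(\Delta):=\sup\Big\{\tr(U\Delta)-\tfrac14|U|^2:\ U=U^*,\ \|U\|\le1\Big\}=\sum_ih(x_i),
\]
where $h(x)=x^2$ for $|x|\le\frac12$ and $h(x)=|x|-\frac14$ otherwise. For $B>0$
put $\cN_B(\Delta):=\cN(B^{-1/2}\Delta B^{-1/2})$. The function $\cN$ is even and
convex, and $\cN(c\Delta)\le c^2\cN(\Delta)$ for $c\ge1$. The two formulas for
$\cN$ give
\begin{gather}
\|\Delta\|_1-d/4\le\cN(\Delta)\le\|\Delta\|_1,\label{N1}\\
|\tr(U\Delta)|\lesssim|U|^2+\cN(\Delta)\quad\text{if }\|U\|\lesssim1.\label{N2}
\end{gather}
Moreover, if $c\ge1$, $\mu$ is a signed measure of total variation at most $c$, and
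$B'\le cB$, then
\begin{equation}\label{N3}
\cN\Big(\int\Delta\,\dif\mu\Big)\le c\int\cN(\Delta)\,\dif|\mu|,\qquad
\cN_B(\Delta)\le c^2\cN_{B'}(\Delta).
\end{equation}

For $a\ge0$ and $B>0$ define
\begin{gather*}
w(a):=(\det a)^{\frac1{2d}},\qquad
\cS(a,B):=\tr(B^{-1}a)-d-\log\det(B^{-1}a),\\
\cB(a,B):=w(B)+\nabla w(B)\cdot(a-B)-w(a).
\end{gather*}
The function $w$ is increasing and concave, and $w(a)\le(\tr a/d)^{1/2}$.
In particular $\cB\ge0$.

\begin{lemma}\label{lem:mat}
\begin{enumerate}[(i)]
\item $\cN_B(a-B)\lesssim\cS(a,B)$, and the reverse inequality holds if $a\ge B/2$.
\item For $u\ge0$, both $\cN_B(u(a-B))$ and $\cS(a,B)$ are convex functions of $B^{-1}$.
\item $w(B)\cN_B(a-B)\lesssim d\,\cB(a,B)$. If $w(a)\ge\eta w(B)$ with $\eta>0$, then
also $w(B)\cS(a,B)\lesssim_\eta d\,\cB(a,B)$.
\item If $a>0$ and $0\le q\le1$, then $\cB(a,(1-q)B+qa)\le\cB(a,B)$.
\end{enumerate}
\end{lemma}

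\begin{proof}
For (i), compare $h(x-1)$ with $x-1-\log x$. The quantities in (ii) are traces of
convex functions of $a^{1/2}B^{-1}a^{1/2}$. For (iii), let $\alpha$ and $\gamma$ be
the arithmetic and geometric means of the eigenvalues of $B^{-1}a$. Then
\[
\cB(a,B)=\tfrac12w(B)\big[(\alpha-\gamma)+(1-\sqrt\gamma)^2\big],\qquad
\cS(a,B)=d\big[(\alpha-\gamma)+(\gamma-1-\log\gamma)\big].
\]
This gives the second claim, and by (i) the first one when $\gamma\ge\frac14$.
When $\gamma<\frac14$, use $\cN_B(a-B)\le d(1+\alpha)$. For (iv), the function
$f(s)=w(a+s(B-a))$ is concave, so $\cB(a,a+s(B-a))=f(s)-sf'(s)-f(0)$ increases
with $s$.
\end{proof}

\subsection{Moving averages}\label{sec:mov}
Let $A$ be a function from $[0,1]$ to the nonnegative matrices such that
\begin{equation}\label{norm}
\int_0^1\tr A_t\,\dif t\le d,
\end{equation}
and set $A_t=\Id$ for $t<0$. For integers $k\ge0$ define
\[
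R_k:=\e^{-k},\qquad M_k(t):=R_k^{-1}\int_{-\infty}^t\e^{-(t-t')/R_k}A_{t'}\,\dif t' .
\]
Thus $M_k>0$, $M_k(0)=\Id$ and $R_kM_k'=A-M_k$. Let $\fm(t)$ be the supremum of the
averages of $1+\tr A/d$ over the subintervals of $(-\infty,1]$ that contain $t$.
Then $\tr M_k(t)\le d\,\fm(t)$. By the Hardy--Littlewood inequality, for $y>0$,
$\gamma\in\{\frac12,\frac23\}$ and measurable $\mathcal U\subset[0,1]$,
\begin{equation}\label{HL}
|\{t\in[0,1]:\fm(t)>y\}|\lesssim1/y,\qquad
\int_{\mathcal U}\fm^\gamma\,\dif t\lesssim|\mathcal U|^{1-\gamma}.
\end{equation}
Put $b_{j,l}(t):=\cB(M_l(t),M_j(t))$.

\begin{lemma}\label{lem:tele}
For every $m\ge0$ we have $\sum_{j\ge0}\int_0^1b_{j,j+m}(t)\,\dif t\lesssim m$.
\end{lemma}

\begin{proof}
We may assume $m\ge1$. Let $q=\e^{-m}$ and $D=(M_j-qM_{j+m})/(1-q)$. Then
$D(0)=\Id$ and $R_jD'=M_{j+m}-D$, so $D>0$. Since $M_j=(1-q)D+qM_{j+m}$,
Lemma \ref{lem:mat}(iv) and the concavity of $w$ give
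\begin{align*}
b_{j,j+m}\le\cB(M_{j+m},D)&=R_j\,w(D)'+w(D)-w(M_{j+m})\\
&\le R_j\,w(D)'+\frac{w(M_j)-w(M_{j+m})}{1-q}.
\end{align*}
By \eqref{norm}, $R_jw(D(1))\lesssim R_j^{1/2}$ and
$0\le\int_0^1w(M_j)\,\dif t\le\sqrt2$. Integrate in $t$ and sum in $j$. The last
term telescopes.
\end{proof}

\section{An estimate at a fixed time}\label{sec:fixed}

Fix $\tau\ge r_0>0$. We use the logarithmic time $s\ge0$ given by
\[
r(s):=r_0\e^{-s},\qquad t(s):=\tau-r(s),\qquad t_k:=t(k),\qquad a_s:=A_{t(s)}.
\]
Let $B_k$, $k\ge0$, be $\cF_{t_k}$-measurable positive definite matrices, and put
$B_{-1}:=B_0$. The freezing error on the $k$-th scale is
\begin{equation}\label{beta}
\beta_k:=\int_0^1\cN_{B_k}(\Delta^k_u)\,\dif u+\cN_{B_k}(\Delta^k_1)+\cS(B_k,B_{k-1}),
\quad \Delta^k_u:=\int_k^{k+u}(a_s-B_k)\,\dif s .
\end{equation}

\begin{proposition}\label{prop:fixed}
Let $L\ge d$. Assume that almost surely
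\[
B_k\le\e^{1/8}B_{k-1}\ \text{ for all }k,\qquad B_0\ge\e^{-1}\Id,\qquad\sum_k\beta_k\le L,
\]
and that $a_s$ and $B_k$ equal one matrix $B_\infty$ for all large $s$ and $k$.
Then for every open $\cO\subset\R^{2d}$ and $\delta\in(0,1)$,
\[
\Prob(Z_\tau\in\cO)\le\delta+\e^{CL/\delta}r_0^{-2d}|\cO| .
\]
\end{proposition}

\subsection{The frozen precision matrix}
For $s\in[k,k+1)$ write $B_s=B_k$, $\Pi_s=B_k^{-1}$ and $\Delta_s=\Delta^k_{s-k}$.
Since $\Delta_s\ge-B_s$, we may define
\[
Q_s:=(B_s+\tfrac12\Delta_s)^{-1},\qquad U_s:=Q_s-\Pi_s,\qquad G_s:=Q_sa_sQ_s-\Pi_s .
\]
For $s<0$ set $a_s=B_s=B_0$ and $Q_s=\Pi_s=B_0^{-1}$, so that $U_s=G_s=0$.
Inside each interval $[k,k+1)$,
\begin{equation}\label{G}
G=QBQ-\Pi-2U',\qquad U_k=0 .
\end{equation}

To work \emph{in the frame $j$} means to conjugate $a,B,\Delta$ by $B_j^{-1/2}$,
and $\Pi,Q,U,G$ and their linear combinations by $B_j^{1/2}$. This does not change
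the traces that occur below. For a matrix of the second kind, passing from the frame
$i$ to a frame $j\ge i$ multiplies $\|\cdot\|$ and $|\cdot|$ by at most $\e^{(j-i)/8}$.
Put
\[
\bar\beta_j:=\sum_{i\le j}\e^{-(j-i)/2}\beta_i,\qquad\text{so that}\qquad
\sum_j\bar\beta_j\lesssim L .
\]
An absolutely continuous symmetric matrix function $W$ on $[j,j+1)$ is called
\emph{mild} if, in the frame $j$,
\[
\|W_s\|+\|W_s'\|\lesssim1,\qquad|W_s|^2\lesssim\bar\beta_j,\qquad
|W'_s|^2\lesssim\bar\beta_j+|U_s|^2 .
\]
For a function $\varphi$ on $[0,\infty)$ we write
$(\varphi*G)_s=\int_0^\infty\varphi(u)G_{s-u}\,\dif u$ and
$\bar\varphi(u)=\int_u^\infty\varphi$.

\begin{lemma}\label{lem:stage}
The following hold on $[j,j+1)$ in the frame $j$, with integrals over this interval.
\begin{enumerate}[(i)]
\item $\|U_s\|\le1$, $|U_s|^2\lesssim\cN(\Delta_s)$, and
$|\int\tr(U(a-\Id))|+\int\tr(U^2a)\lesssim\beta_j$.
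\item If $W$ is mild, then $|\int\tr(W(a-\Id))|+\int\tr(W^2a)\lesssim\bar\beta_j$.
\item If $\varphi$ is a linear combination of $\e^{-u},\e^{-2u},\e^{-3u}$ with
absolute coefficients, then $\varphi*G+2\varphi(0)U$ and
$\varphi*\Pi-\bar\varphi(0)\Pi$ are mild.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $U=f(\Delta)$ with $f(x)=-x/(2+x)$, and $|f(x)|\le\min(|x|,1)$ for
$x\ge-1$. This gives the first two claims. Since $\Delta'=a-\Id$, for $m=1,2$,
\[
\int\tr(U^m(a-\Id))=\tr\Phi_m(\Delta^j_1),\qquad
\Phi_m(x):=\int_0^xf^m,\qquad|\Phi_m(x)|\lesssim h(x).
\]
Together with $\int|U|^2\lesssim\beta_j$, this proves the third claim.

(ii) Integration by parts gives
$\int\tr(W\Delta')=\tr(W_{(j+1)-}\Delta^j_1)-\int\tr(W'\Delta)$. Apply \eqref{N2}
and (i). For the second integral, note that $W^2$ is also mild and that
$\tr(W^2a)=|W|^2+\tr(W^2\Delta')$.

(iii) By \eqref{G} and integration by parts,
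\begin{align}
(\varphi*G)_s+2\varphi(0)U_s&=\big(\varphi*(QBQ-\Pi)-2\varphi'*U\big)_s
-2\sum_{1\le i\le s}\varphi(s-i)U_{i-},\notag\\
(\varphi*\Pi)_s-\bar\varphi(0)\Pi_s&=\sum_{1\le i\le s}\bar\varphi(s-i)(\Pi_{i-1}-\Pi_i).
\label{Pi}
\end{align}
On $[i,i+1)$ and in the frame $i$ we have $QBQ-\Pi=2U+U^2$ and
$\int|U|^2+|U_{(i+1)-}|^2\lesssim\beta_i$. In the same frame the eigenvalues of
$\Pi_{i-1}-\Pi_i$ are $x-1$, where $x\in(0,\e^{1/8}]$ runs over the eigenvalues of
$B_{i-1}^{-1}B_i$. Hence $\|\Pi_{i-1}-\Pi_i\|\le1$ and
$|\Pi_{i-1}-\Pi_i|^2\lesssim\beta_i$. All the kernels and their derivatives are
$O(\e^{-u})$. After passing to the frame $j$, the contribution of the $i$-th scale
thus carries a factor $O(\e^{-7(j-i)/8})$. The Cauchy--Schwarz inequality gives the
required bounds. Differentiating in $s$ produces terms of the same type, plus
multiples of $U_s$ and $U_s^2$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:fixed}}
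(i) \emph{The bridge densities.} Set $Y_s:=(X_{t(s)}+r(s)V_{t(s)},V_{t(s)})$ and
$\dif\xi_s:=r(s)^{-1/2}\dif V_{t(s)}$. Then
\[
\dif\langle\xi\rangle_s=a_s\,\dif s,\qquad
\dif Y_s=(r^{3/2}\dif\xi_s,\,r^{1/2}\dif\xi_s),\qquad Y_\infty=Z_\tau .
\]
For $z=(z_1,z_0)\in\R^{2d}$ and $s\in\R$ define
\[
\ell_s(z):=6r(s)^{-3/2}z_1-2r(s)^{-1/2}z_0,\qquad
\Gamma_s(z,z'):=\int_{-\infty}^s\ell_u(z)\cdot(QaQ)_u\ell_u(z')\,\dif u .
\]
For $u\le s$ we have $\ell_u(\dif Y_s)=g(s-u)\,\dif\xi_s$, where
$g(u):=6\e^{-3u/2}-2\e^{-u/2}$. We shall use $g(0)=4$ and the kernels
\[
\phi(u):=\tfrac14g(u)^2=9\e^{-3u}-6\e^{-2u}+\e^{-u},\qquad
\phi_m(u):=\e^{-mu}g(u),\quad m\in\{\tfrac12,\tfrac32\}.
\]
They are of the type allowed in Lemma \ref{lem:stage}(iii), and
\[
\int_0^\infty\phi=\int_0^\infty\phi_m=1,\qquad\int_0^\infty\bar\phi=\tfrac12 .
\]

For $y\in\R^{2d}$ let $\theta_s:=Q_s\ell_s(y-Y_s)$ and
\[
\Lambda_s(y):=\exp\Big(-\tfrac12\Gamma_0(y-Y_0,y-Y_0)+\int_0^s\theta\cdot\dif\xi
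-\tfrac12\int_0^s\theta\cdot a\theta\,\dif u\Big).
\]
This is a positive local martingale with $\Lambda_0\le1$, so
$\E\int_\cO\Lambda_s(y)\,\dif y\le|\cO|$. Its logarithm is a quadratic polynomial in
$y$. It\^o's formula shows that
\[
\log\Lambda_s(Y_s+z)=\Theta_s+\chi_s(z)-\tfrac12\Gamma_s(z,z),
\]
where $\Theta_0=0$, $\chi_0=0$ and
\begin{align*}
\dif\chi_s(z)&=\ell_s(z)\cdot Q_s\,\dif\xi_s-\Gamma_s(z,\dif Y_s),\\
\dif\Theta_s&=\chi_s(\dif Y_s)+\big[4\tr(Qa)-2\tr\big((\phi*(QaQ))a\big)\big]\dif s .
\end{align*}
Inserting the two exponentials of $g$, we find
$\chi_s(\dif Y_s)=\zeta_s\cdot\dif\xi_s$ with $\zeta=6\zeta^{3/2}-2\zeta^{1/2}$ and
\[
\zeta^m_s:=\int_0^s\e^{-m(s-u)}K^m_u\,\dif\xi_u,\qquad
K^m:=Q-\phi_m*(QaQ)=U-\phi_m*G-(\phi_m*\Pi-\Pi).
\]

Since $QaQ=B_\infty^{-1}$ for large $s$, direct integration gives
\[
\det\Gamma_s=(1+o(1))\,12^d\,r(s)^{-4d}(\det B_\infty)^{-2},
\]
and the smallest eigenvalue of $\Gamma_s$ tends to infinity. If $Z_\tau\in\cO$, then
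for large $s$ the set $\cO$ contains a ball of fixed radius centred at $Y_s$.
Integrate over this ball, using $\e^{\chi_s(z)}+\e^{\chi_s(-z)}\ge2$ and
$2\pi\ge\sqrt{12}$. By Fatou's lemma,
\begin{equation}\label{mix}
\E\Big[\mathbf 1_\cO(Z_\tau)\det B_\infty\,
\exp\Big(\int_0^\infty\zeta\cdot\dif\xi-2\cD\Big)\Big]\le r_0^{-2d}|\cO|,
\end{equation}
where
\[
\cD:=\int_0^\infty\big[\tr\big((\phi*(QaQ))a\big)-2\tr(Qa)+d\big]\dif s .
\]
The convergence of both integrals is part of the next two steps.

(ii) \emph{The drift.} We claim that
\begin{equation}\label{drift}
\cD\le\tfrac12\log\det B_\infty-\tfrac12\log\det B_0+CL .
\end{equation}
Since $QBQ=UBU+2Q-\Pi$, we have $-2\tr(Qa)+d=\tr(aUBU)-\tr(a\Pi)-\tr(GB)$. Hence
\begin{align*}
\cD&=\int_0^\infty\tr(aUBU)+\int_0^\infty\tr\big((\phi*G+\phi*\Pi-\Pi)(a-B)\big)\\
&\quad+\int_0^\infty\tr\big((\phi*G-G)B\big)+\int_0^\infty\tr\big((\phi*\Pi-\Pi)B\big).
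\end{align*}
The first two integrals are $O(L)$ by Lemma \ref{lem:stage}. Write the increments of
$B$ as sums of jumps. By Fubini's theorem and \eqref{Pi}, the last two integrals add
up to
\[
\frac12\sum_{l\ge1}\tr\big((\Pi_{l-1}-\Pi_l)B_l\big)+\sum_{l\ge1}\tr\big(W_l(B_l-B_{l-1})\big),
\]
where $W_l$ is the left limit at $s=l$ of $\bar\phi*G+\bar\phi*\Pi-\frac12\Pi$.
In the frame $l-1$, Lemma \ref{lem:stage} gives $\|W_l\|\lesssim1$ and
$|W_l|^2\lesssim\bar\beta_{l-1}$, while $\cN(B_l-B_{l-1})\lesssim\beta_l$ by
Lemma \ref{lem:mat}(i). So the second sum is $O(L)$ by \eqref{N2}. Finally,
\[
\tr\big((\Pi_{l-1}-\Pi_l)B_l\big)=\cS(B_l,B_{l-1})+\log\det B_l-\log\det B_{l-1},
\]
and \eqref{drift} follows.

(iii) \emph{The stochastic integral.} By \eqref{N1},
$\int_l^{l+1}\tr(\Pi_la)\lesssim L$. Splitting $\zeta^m$ according to scales and
using $m\ge\frac12$ and $B_l\le\e^{(l-j)/8}B_j$, we obtain
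\begin{align*}
\int_l^{l+1}\zeta^m\cdot a\zeta^m
&\lesssim L\sup_{[l,l+1]}|B_l^{1/2}\zeta^m|^2\\
&\lesssim L\sum_{j\le l}\e^{-(l-j)/2}\sup_{s\in[j,j+1]}
\Big|\int_j^s\e^{m(u-j)}B_j^{1/2}K^m_u\,\dif\xi_u\Big|^2 .
\end{align*}
On $[j,j+1)$ the matrix $K^m$ is a multiple of $U$ plus a mild function. Thus
Lemma \ref{lem:stage} gives $\int_j^{j+1}\tr(K^mB_jK^ma)\lesssim\bar\beta_j$.
By Doob's inequality,
\[
\E\Big(\int_0^\infty\zeta\cdot\dif\xi\Big)^2\lesssim L\,\E\sum_j\bar\beta_j\lesssim L^2 .
\]
So $\int_0^\infty\zeta\cdot\dif\xi\ge-CL/\delta$ outside an event of probability
$\delta$. Combine this with \eqref{mix}, \eqref{drift} and
$\det B_0\ge\e^{-L}$. \qed

\section{Small sets are rarely approached}

In this section $A$ satisfies \eqref{norm}, and we use the notation of
Subsection \ref{sec:mov}. Fix $\delta,\eta\in(0,1]$ and an integer $J\ge3$ with
$\e^J\ge1/\delta$. We assume one of the following conditions:
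\begin{enumerate}
\item[\bf(H$_1$)] $\e^J\ge dJ/(\delta\eta)$;
\item[\bf(H$_2$)] $\kappa^{-1}\Id\le A\le\Id$ for some $\kappa\le\e^J$.
\end{enumerate}
For $\tau\in[\e^{-J},1]$ we use the notation of Section \ref{sec:fixed} with
$r_0=\e^{-J}$. Thus $r_k:=\tau-t_k=R_{k+J}$. With $\alpha:=\e^{-1/8}$, define
\[
D_k:=M_k(t_k),\qquad B_0:=D_0,\qquad B_k^{-1}:=\alpha B_{k-1}^{-1}+(1-\alpha)D_k^{-1}.
\]
These matrices depend only on $A$ before time $t_k$. They satisfy
$\e^{-1}\Id\le B_0$, $\tr B_0\le2d$, $B_k\le\e^{1/8}B_{k-1}$, $B_k\lesssim D_k$, and
\begin{equation}\label{harm}
B_k^{-1}=\sum_{j\le k}c_{jk}D_j^{-1},\qquad\sum_{j\le k}c_{jk}=1,\qquad
0\le c_{jk}\le\e^{-(k-j)/8}.
\end{equation}
Let $\beta_k(\tau)$ be given by \eqref{beta}, and let $\nu(\tau)\le\infty$ be the
first $k$ for which $w(M_k(\tau))<\eta$.

\subsection{The total freezing error}
The following lemma is deterministic.

\begin{lemma}\label{lem:error}
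There is $K_1=K_1(\delta,\eta)\ge2$ such that for all $\tau\in[0,1]$ outside a set
of measure $C\delta$,
\begin{equation}\label{good}
\tau\ge\e^{-J},\qquad\sup_k\tr D_k\le K_1d,\qquad\sum_{k<\nu(\tau)}\beta_k(\tau)\le K_1dJ .
\end{equation}
\end{lemma}

\begin{proof}
(i) Discard the $\tau$ with $\tau<\e^{-J}$ or $\fm(\tau)>1/\delta$. Since
$M_k(t)\le2M_k(\tau)$ on $[t_k,\tau]$, we then have $\tr M_k(t)\le2d/\delta$ on this
interval. We also discard the $\tau$ for which
\begin{equation}\label{burst}
\int_{t_k}^\tau A_t\,\dif t\le R_kD_k
\end{equation}
fails for some $k<\nu(\tau)$. Under {\bf(H$_2$)} there are no such $\tau$.
In general, if \eqref{burst} fails, there is a vector $v$ with
$y:=R_k^{-1}\int_{t_k}^\tau v\cdot A_tv\,\dif t>v\cdot D_kv$. Then
\[
v\cdot M_k(\tau)v\le2y,\qquad v\cdot M_{k+J}(\tau)v\ge\e^{J-1}y .
\]
So $M_k^{-1}M_{k+J}$ has an eigenvalue at least $\e^{J-1}/2$ at time $\tau$, and
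Lemma \ref{lem:mat}(iii) gives $b_{k,k+J}(\tau)\gtrsim\eta\e^J/d$. By
Lemma \ref{lem:tele}, the set of these $\tau$ has measure
$\lesssim dJ/(\eta\e^J)$, which is at most $\delta$ under {\bf(H$_1$)}.

For the remaining $\tau$, and for $j<\nu(\tau)$ and $t\in[t_j,\tau]$, we have
\begin{equation}\label{comp}
\tfrac12D_j\le M_j(t)\le2D_j,\qquad\eta/2\le w(M_j(t))\le(2/\delta)^{1/2}.
\end{equation}
In the rest of this proof the implicit constants may depend on $\delta$ and $\eta$.

(ii) Let $j<\nu(\tau)$, $l>j$, $q=\e^{j-l}$ and $P=M_l-M_j$. The equations for
$M_j$ and $M_l$ give $(1-q)M_j'=P/R_j+qP'$. Hence, for $t\in[t_j,\tau]$,
\[
(1-q)(M_j(t)-D_j)=R_j^{-1}\int_{t_j}^tP\,\dif t'+q\big(P(t)-P(t_j)\big).
\]
By \eqref{N3}, \eqref{comp} and Lemma \ref{lem:mat}(iii) we have
$\cN_{D_j}(P)\lesssim\cN_{M_j}(P)\lesssim d\,b_{j,l}$ on $[t_j,\tau]$. Therefore
\begin{equation}\label{master}
\cN_{D_j}(M_j(t)-D_j)+\cN_{D_j}(M_l(t)-D_j)\lesssim d\,b^*_{j,l}(t),
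\end{equation}
where
\[
b^*_{j,l}(t):=b_{j,l}(t)+b_{j,l}(t_j)+r_j^{-1}\int_{t_j}^\tau b_{j,l}(t')\,\dif t' .
\]

(iii) Let $k<\nu(\tau)$ and $u\in[0,1]$. By \eqref{harm} and Lemma \ref{lem:mat}(ii),
\[
\cN_{B_k}(\Delta^k_u)\le\sum_{j\le k}c_{jk}\,
\cN_{D_j}\Big(\int_{t_k}^{t(k+u)}\frac{A_t-D_j}{\tau-t}\,\dif t\Big).
\]
Substitute $A-D_j=(1+r_k\partial_t)(M_{k+J}-D_j)$ and integrate by parts. Since
$r_k/\e\le\tau-t\le r_k$, the inner integral becomes $\int(M_{k+J}-D_j)\,\dif\mu$,
where $\mu$ is a signed measure of bounded total variation on $[t_k,t(k+u)]$.
The translate of $\mu$ by $-\tau$ does not depend on $\tau$. We can now apply
\eqref{N3} and \eqref{master} with $l=k+J$.

Next let $1\le k<\nu(\tau)$. The eigenvalues of $B_{k-1}^{-1}B_k$ are
$(\alpha+(1-\alpha)/y)^{-1}$, where $y$ runs over the eigenvalues of
$B_{k-1}^{-1}D_k$. Each of them lies between $1$ and $y$. Hence
\[
\cS(B_k,B_{k-1})\le\cS(D_k,B_{k-1})\le\sum_{j<k}c_{j,k-1}\,\cS(D_k,D_j).
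\]
Evaluating $M_j$ and $M_k$ at $t_k$, we have the identity
\[
\cS(D_k,D_j)=\cS(M_k,M_j)+\cS(M_j,D_j)+\tr\big((D_j^{-1}-M_j^{-1})(M_k-M_j)\big).
\]
By \eqref{comp} and Lemma \ref{lem:mat}(iii), the first term is
$\lesssim d\,b_{j,k}(t_k)$. By \eqref{comp}, Lemma \ref{lem:mat}(i) and \eqref{N2},
the other two are $\lesssim\cN_{D_j}(M_j-D_j)+\cN_{M_j}(M_k-M_j)$. So
\eqref{master} gives $\cS(D_k,D_j)\lesssim d\,b^*_{j,k}(t_k)$.

(iv) We have shown that there are measures $\mu_{jk}$ on $[0,r_j]$, independent of
$\tau$ and of uniformly bounded mass, such that
\[
\sum_{k<\nu(\tau)}\beta_k(\tau)\lesssim d\sum_{j\le k}\e^{-(k-j)/8}
\int(b_{j,k+J}+b_{j,k})(\tau-u)\,\mu_{jk}(\dif u).
\]
By Lemma \ref{lem:tele}, the integral of the right side over $\tau\in[\e^{-J},1]$ is
$\lesssim d\sum_m\e^{-m/8}(m+J)\lesssim dJ$. Chebyshev's inequality completes the
proof.
\end{proof}

\subsection{The hitting estimate}
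Let $Z$ be a kinetic process satisfying the above assumptions almost surely.
For $K\ge1$ and $0\le t<\tau$, with $r=\tau-t$, set
\[
\mathrm{Box}(t,\tau):=\big\{(x,v):\ |v-V_t|<K\sqrt{dr},\ \ |x-X_t-rV_t|<K\sqrt{dr^3}\big\}.
\]
We say that $t$ is \emph{admissible} for $\tau$ if $\tau-t\le\e^{-J}$, and
$w(M_k(\tau))\ge\eta$ for every $k\ge0$ with $r_k\ge\tau-t$.

\begin{proposition}\label{prop:hit}
There is $K=K(\delta,\eta)$ with the following property. Let
$\cO\subset\R^{1+2d}$ be open with $|\cO|\le\e^{-KdJ}$. Let
$\mathcal H\subset\Omega\times[0,1]$ be measurable, and suppose that for each
$(\omega,\tau)\in\mathcal H$ there is an admissible $t$ with
$\{\tau\}\times\mathrm{Box}(t,\tau)\subset\cO$. Then
$(\Prob\otimes\dif\tau)(\mathcal H)\lesssim\delta$.
\end{proposition}

\begin{proof}
Put $L=K_1dJ$. Fix $\tau\ge\e^{-J}$ and an integer $n\ge1$, and let $\cO_\tau$ be
the section of $\cO$. Let $T$ be the first time $t\ge t_0$ at which one of the
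following occurs:
\begin{enumerate}[(a)]
\item $\mathrm{Box}(t,\tau)\subset\cO_\tau$;
\item $t=t_k$ with $k\ge1$, and either $\tr D_k>K_1d$ or
$\sum_{i<k}\beta_i+\cS(B_k,B_{k-1})>L$;
\item $t=t(s)$ with $s\in(k,k+1]$ and $\int_k^s\tr(B_k^{-1}a_u)\,\dif u=4L$;
\item $t=t_n$.
\end{enumerate}
The box is open and depends continuously on $t$, so (a) defines a closed set of
times. Thus $T$ is a stopping time. Let $k_*$ be determined by
$t_{k_*}<T\le t_{k_*+1}$, with $k_*=0$ if $T=t_0$. Let $\tilde Z$ agree with $Z$
until $T$, and let it be driven afterwards by an independent Brownian motion with
covariance $B_{k_*}$. Put $\tilde B_k=B_{k\wedge k_*}$, which is
$\cF_{t_k}$-measurable.

Consider the errors \eqref{beta} of $(\tilde Z,\tilde B)$. By (b), the terms that
are known at time $t_{k_*}$ add up to at most $L$. By (c) and \eqref{N1}, the rest
of the $k_*$-th error is $O(L)$. The later errors vanish. So
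Proposition \ref{prop:fixed} gives
\[
\Prob(\tilde Z_\tau\in\cO_\tau)\le\delta+\e^{CL/\delta}\e^{2dJ}|\cO_\tau| .
\]
Moreover $\tr B_{k_*}\lesssim K_1d$. For $K$ large, Chebyshev's inequality shows that
$\tilde Z_\tau\in\mathrm{Box}(T,\tau)$ with probability at least $\frac12$,
conditionally on $\cF_T$. Hence
\begin{equation}\label{hit}
\Prob\big(\mathrm{Box}(T,\tau)\subset\cO_\tau\big)\le2\delta+2\e^{CL/\delta+2dJ}|\cO_\tau| .
\end{equation}

Now suppose that \eqref{good} holds and that (a) holds at an admissible time
$t<t_n$. Every $k$ with $t_k\le t$ satisfies $k<\nu(\tau)$. So (b) does not occur
up to time $t$. Neither does (c), because \eqref{N1} gives
$\int_k^{k+1}\tr(B_k^{-1}a)\le2d+\beta_k\le3L$. Thus the event in \eqref{hit}
occurs. Integrate \eqref{hit} in $\tau$, take $K$ large, and let $n\to\infty$.
Lemma \ref{lem:error} accounts for the pairs $(\omega,\tau)$ at which \eqref{good}
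fails.
\end{proof}

\section{Occupation estimates}

We can now state the two probabilistic results.

\begin{theorem}\label{thm:main}
There are absolute constants $N_0$ and $C$ such that for all $d\ge1$,
$p\ge N_0d\log(2d)$ and $T>0$, every kinetic process \eqref{proc} and every Borel
function $F\ge0$,
\[
\E\int_0^T(\det A_t)^{\frac1{2d}}F(t,Z_t)\,\dif t\le C\,T^{\frac12-\frac{d+1}p}\,
\E\Big[\Big(\det\int_0^TA_t\,\dif t\Big)^{\frac1{2d}-\frac1p}\Big]\|F\|_p .
\]
\end{theorem}

\begin{theorem}\label{thm:ell}
For each $\kappa\ge1$ there is $N(\kappa)$ such that for all $d\ge1$ and
$p\ge N(\kappa)d$, every kinetic process with $\kappa^{-1}\Id\le A\le\Id$ and every
Borel function $F\ge0$,
\[
\E\int_0^1F(t,Z_t)\,\dif t\le4\|F\|_p .
\]
\end{theorem}

For $C_*,\eps_*\ge0$, let $\mathbf P(C_*,\eps_*)$ be the following statement:
every kinetic process that satisfies \eqref{norm} almost surely obeys
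\[
\E\int_0^1w(A_t)F(t,Z_t)\,\dif t\le C_*\|F\|_p+\eps_*\|F\|_\infty
\]
for all bounded Borel $F\ge0$, where $\|F\|_\infty=\sup F$. By approximation it is
enough to check this for $F\in C_c(\R^{1+2d})$. Clearly $\mathbf P(0,1)$ holds.
We shall improve it by iteration.

We use the cylinders
\[
\mathcal Q_\rho(t,x,v):=\big\{(t',x',v'):|t'-t|<\rho^2,\ |v'-v|<\sqrt d\rho,\
|x'-x-(t'-t)v|<\sqrt d\rho^3\big\}.
\]
Their volume is $c_d\rho^{4d+2}$ with $1\le c_d\le C^d$. Given $F$ and $Z$, put
\[
H(t,\rho):=\sup_{\rho'\ge\rho}\frac1{|\mathcal Q_{\rho'}|}\int_{\mathcal Q_{\rho'}(t,Z_t)}F^p .
\]

\subsection{Removing the normalization}

\begin{lemma}\label{lem:loc}
Let $p\ge100\,d\log(2d)$ and assume $\mathbf P(C_*,\eps_*)$. Let $Z$ be any kinetic
process on $[0,1]$, let $\bar A=\int_0^1A_t\,\dif t$, and let $F\ge0$ be bounded and
Borel. Then $\mathcal E:=\E\int_0^1w(A_t)F(t,Z_t)\,\dif t$ satisfies
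\begin{align}
\mathcal E&\lesssim C_*\|F\|_p\,\E\,w(\bar A)^{1-2d/p}+\eps_*\|F\|_\infty\,\E\,w(\bar A),
\label{glob}\\
\mathcal E&\lesssim\big(C_*H(0,1)^{1/p}+\eps_*\|F\|_\infty\big)
\big(\E\,w(\bar A)\big)^{1/2}\big(\E(1+\tr\bar A/d)^{2/3}\big)^{1/2}.\label{loc}
\end{align}
\end{lemma}

\begin{proof}
By stopping and monotone convergence we may assume that $\tr\bar A$ is bounded.
For $\epsilon>0$ let $\Sigma(t)=\epsilon\Id+\int_0^tA$. Set $T_0=0$ and
$\Sigma_i=\Sigma(T_i)$. Let $T_{i+1}$ be the first time $t>T_i$ at which
\[
t=1,\quad\text{or}\quad t-T_i=1/d,\quad\text{or}\quad
\tr\big(\Sigma_i^{-1}(\Sigma(t)-\Sigma_i)\big)=1 .
\]
On $[T_i,T_{i+1}]$ make the change of variables
\[
t=T_i+t'/d,\quad V=V_{T_i}+d^{-1/2}\Sigma_i^{1/2}V',\quad
X=X_{T_i}+(t-T_i)V_{T_i}+d^{-3/2}\Sigma_i^{1/2}X' .
\]
The new process, with $V'$ stopped at the end of the block, has covariance
$\Sigma_i^{-1/2}A\Sigma_i^{-1/2}$ and satisfies \eqref{norm}. The Jacobian is
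$d^{-1-2d}\det\Sigma_i$, and $d^{(1+2d)/p}\lesssim1$. Hence
\begin{equation}\label{block}
\E\Big[\int_{T_i}^{T_{i+1}}w(A)F\,\dif t\,\Big|\,\cF_{T_i}\Big]
\lesssim\frac1d\Big(C_*w(\Sigma_i)^{1-2d/p}\|F\|_p+\eps_*w(\Sigma_i)\|F\|_\infty\Big).
\end{equation}
At most $d+1$ blocks end by one of the first two rules. Across any other block
$\det\Sigma$ at least doubles. Thus, for $\gamma\in[\frac12,1]$,
\[
\sum_iw(\Sigma_i)^\gamma\le w(\Sigma(1))^\gamma\Big(d+1+\sum_{j\ge0}2^{-j\gamma/(2d)}\Big)
\lesssim d\,w(\Sigma(1))^\gamma .
\]
Sum \eqref{block} and let $\epsilon\to0$ to obtain \eqref{glob}.

For \eqref{loc}, end a block also when $|V-V_0|$ first reaches one of the levels
$2^m\sqrt d$, $m\ge0$. This adds $O(1+\log\varrho)$ blocks, where
$\varrho=1+\sup_{[0,1]}|V-V_0|/\sqrt d$. During the $i$-th block the path
$(t,Z_t)$ stays in $\mathcal Q_{\rho_i}(0,Z_0)$ for an $\cF_{T_i}$-measurable radius
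$\rho_i\in[1,4\varrho]$. We may restrict $F$ to this cylinder, and so replace
$\|F\|_p$ in \eqref{block} by $CH(0,1)^{1/p}\varrho^{(4d+2)/p}$. Let
$y=\varrho^2+\tr\bar A/d$. Since $w(\bar A)\le y^{1/2}$ and
$(1+\log\varrho)\varrho^{(4d+2)/p}\lesssim y^{1/12}$, summation gives
\[
\mathcal E\lesssim\big(C_*H(0,1)^{1/p}+\eps_*\|F\|_\infty\big)\,
\E\big[w(\bar A)^{1/2}y^{1/3}\big].
\]
Lenglart's inequality \cite[Chapter IV, Section 4]{RY} gives
$\E\sup|V-V_0|^{4/3}\le4\,\E(\tr\bar A)^{2/3}$. Now \eqref{loc} follows from the
Cauchy--Schwarz inequality.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $\delta\in(0,1)$ be an absolute constant, to be chosen at the end. Put
$\eta=\e^{-4}\delta$, and let $J\ge3$ be the smallest integer satisfying
{\bf(H$_1$)}. Then $J\lesssim_\delta\log(2d)$. Let $K$ be the constant of
Proposition \ref{prop:hit}. Let $p\ge100\,d\log(2d)$ and assume
$\mathbf P(C_*,\eps_*)$. Take a process satisfying \eqref{norm}, and a nonnegative
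$F\in C_c(\R^{1+2d})$ with $\|F\|_p=1$. Then $H$ is continuous in $t$, and
\begin{equation}\label{H}
H(t,\rho)\le\rho^{-4d-2},\qquad H(t,\rho/\sqrt2)\le2^{2d+1}H(t,\rho).
\end{equation}

(i) \emph{The small set.} For $h_0>0$ let $\cO$ be the union of the cylinders
$\mathcal Q_{2K\rho}(z)$ over all $\rho>0$ and $z\in\R^{1+2d}$ such that the average
of $F^p$ on $\mathcal Q_\rho(z)$ exceeds $h_0/2$. If $\mathcal Q_{\rho'}(z')$ meets
$\mathcal Q_\rho(z)$ and $\rho'\le2\rho$, then
$\mathcal Q_{2K\rho'}(z')\subset\mathcal Q_{CK\rho}(z)$. So Vitali's covering
argument gives $|\cO|\le2(CK)^{4d+2}/h_0$. We choose $h_0=\e^{K_2dJ}$, with
$K_2=K_2(\delta)$ so large that
\[
|\cO|\le\e^{-KdJ},\qquad h_0>(2\e^J)^{2d+1}.
\]

(ii) \emph{Stopping intervals.} Choose $m_0$ with $\e^{-J}\le2^{-m_0}<2\e^{-J}$,
and let $n>m_0$. We consider the dyadic intervals $I\subset[0,1)$ with
$2^{-n}\le|I|\le2^{-m_0}$. Write $l(I)$ for the left endpoint of $I$, $\hat I$ for
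its dyadic parent, and
\[
W_I:=[\,l(I)-\e^J|I|,\ l(I)\,).
\]
Call $I$ \emph{heavy} if $H(t,\sqrt{|I|})\ge h_0$ for some $t\in[l(\hat I),l(I)]$,
and in that case let $\sigma_I$ be the first such $t$. Otherwise put
$\sigma_I=l(I)$. Call $I$ \emph{thin} if it is not heavy and
$w\big(|W_I|^{-1}\int_{W_I}A\big)<\delta$. Let $\mathcal I$ be the family of maximal
intervals that are heavy or thin.

Each $\sigma_I$ is a stopping time, and $\{I\in\mathcal I\}\in\cF_{\sigma_I}$.
By \eqref{H}, a heavy interval has length less than $\e^{-J}/2$. We also have
\begin{equation}\label{Hstop}
H(\sigma_I,\sqrt{|I|})\le2^{2d+1}h_0,\qquad I\in\mathcal I .
\end{equation}
This is clear if $I$ is thin, and follows by continuity if $I$ is heavy and
$\sigma_I>l(\hat I)$. In the remaining case it follows from \eqref{H}, because
$\hat I$ is not heavy.

The part of $[0,1)$ not covered by $\mathcal I$ consists of intervals $I$ of length
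$2^{-n}$ with $H(l(I),2^{-n/2})<h_0$. By uniform continuity,
$F(t,Z_t)\le h_0^{1/p}+o(1)$ on these intervals as $n\to\infty$. Since
$\int_0^1w(A)\le1$ and $F$ is bounded, they contribute at most $h_0^{1/p}+o(1)$ to
$\E\int_0^1w(A)F\,\dif t$.

(iii) \emph{Heavy intervals.} Let $I\in\mathcal I$ be heavy, and let $\tau$ lie in
its right half. Then $|I|/2\le\tau-\sigma_I\le2|I|\le\e^{-J}$, and by the definition
of $\cO$,
\[
\{\tau\}\times\mathrm{Box}(\sigma_I,\tau)
\subset\mathcal Q_{2K\sqrt{|I|}}(\sigma_I,Z_{\sigma_I})\subset\cO .
\]
The time $\sigma_I$ is admissible for $\tau$. Indeed, if $r_k\ge\tau-\sigma_I$, then
$I$ has a proper ancestor $I'$ with $r_k\le|I'|\le\min(4r_k,2^{-m_0})$. This
ancestor is neither heavy nor thin. Since $|W_{I'}|\ge R_k$ and
$W_{I'}\subset[\tau-8R_k,\tau]$, we get
\[
M_k(\tau)\ge\e^{-8}|W_{I'}|^{-1}\int_{W_{I'}}A,\qquad\text{hence}\qquad w(M_k(\tau))\ge\eta .
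\]
Proposition \ref{prop:hit} now yields
\begin{equation}\label{heavy}
\E\sum_{I\in\mathcal I,\ I\text{ heavy}}|I|\lesssim\delta .
\end{equation}

(iv) \emph{Thin intervals.} For $I\in\mathcal I$ let $\bar A_I$ be the average of
$A$ over the interval from $\sigma_I$ to the right endpoint of $I$. Then
$1+\tr\bar A_I/d\le\inf_I\fm$. Select the rightmost thin $I\in\mathcal I$, and
discard the thin members of $\mathcal I$ that are contained in $W_I$. Repeat this
with the remaining ones. The windows $W_I$ of the selected intervals are disjoint
and lie in $[-2,1]$. So the selected intervals have total length at most
$3\e^{-J}\le3\delta$. By concavity, the intervals $I'$ discarded because of $I$
satisfy
\[
\sum_{I'}|I'|\,w(\bar A_{I'})\le|W_I|\,w\Big(|W_I|^{-1}\int_{W_I}A\Big)\le\delta|W_I| .
\]
Let $\mathcal U$ be the union of the heavy members of $\mathcal I$ and the selected
intervals. Then $\E|\mathcal U|\lesssim\delta$ by \eqref{heavy}, and \eqref{HL} gives
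\begin{equation}\label{small}
\E\sum_{I\in\mathcal I}|I|\,w(\bar A_I)\le3\delta+\E\int_{\mathcal U}\fm^{1/2}\lesssim\delta^{1/2},
\qquad\sum_{I\in\mathcal I}|I|(1+\tr\bar A_I/d)^{2/3}\lesssim1 .
\end{equation}

(v) \emph{Iteration.} For $I\in\mathcal I$, apply \eqref{loc} conditionally on
$\cF_{\sigma_I}$ to the process between $\sigma_I$ and the right endpoint of $I$.
This interval has length between $|I|$ and $2|I|$. The scaling
$(t,x,v)\mapsto(\rho^2t,\rho^3x,\rho v)$ that brings it to unit length preserves $A$
and the family of cylinders. By \eqref{Hstop}, the Cauchy--Schwarz inequality and
\eqref{small},
\[
\E\sum_{I\in\mathcal I}\int_Iw(A)F\,\dif t
\le C_1\delta^{1/4}\big(C_*h_0^{1/p}+\eps_*\|F\|_\infty\big),
\]
where $C_1$ is absolute. Fix $\delta$ so that $C_1\delta^{1/4}\le\frac14$. Then
$\log h_0\lesssim d\log(2d)$, so there is an absolute $N_0\ge100$ such that
$h_0^{1/p}\le2$ for $p\ge N_0d\log(2d)$. Adding the contribution from (ii) and
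letting $n\to\infty$, we find that
\[
\mathbf P(C_*,\eps_*)\quad\text{implies}\quad\mathbf P(2+C_*/2,\ \eps_*/4).
\]
Starting from $\mathbf P(0,1)$ and passing to the limit, we obtain $\mathbf P(4,0)$.
Now \eqref{glob} and monotone convergence give the theorem for $T=1$. The general
case follows from the scaling $(t,x,v)\mapsto(Tt,Tx,v)$. \qed

\subsection{Proof of Theorem \ref{thm:ell}}
Let $p\ge6d$. Let $\mathbf P'(C_*,\eps_*)$ be the statement that
\[
\E\int_0^1F(t,Z_t)\,\dif t\le C_*\|F\|_p+\eps_*\|F\|_\infty
\]
for all kinetic processes with $\kappa^{-1}\Id\le A\le\Id$ and all bounded Borel
$F\ge0$. This class is preserved by restarting and by the scaling used in step (v)
above. Its members satisfy \eqref{norm}, and $\mathbf P'(0,1)$ holds.

Assume $\mathbf P'(C_*,\eps_*)$, and extend $A$ by $\Id$ after time $1$. Let $T_m$,
$m\ge0$, be the first time at which $|V-V_0|=2^m\sqrt d$, and let $T_{-1}=0$.
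By Doob's inequality, $\Prob(T_m<1)\le4^{-m}$. Before time $T_{m+1}\wedge1$ the path
stays in $\mathcal Q_{2^{m+2}}(0,Z_0)$. Restart at each $T_m$, with $F$ restricted to
this cylinder, and sum over $m$. Since $(4d+2)/p\le1$, we get
\begin{equation}\label{loc2}
\E\int_0^1F(t,Z_t)\,\dif t\lesssim C_*H(0,1)^{1/p}+\eps_*\|F\|_\infty .
\end{equation}

Now take $\eta=\kappa^{-1/2}$, and let $J\ge3$ be the smallest integer with
$\e^J\ge\max(\kappa,1/\delta)$. Then {\bf(H$_2$)} holds, and $J$ does not depend on
$d$. Repeat steps (i)--(iii) of the previous proof, with $\mathcal I$ consisting of
the maximal heavy intervals only. The constant $K_2$ now depends on $\delta$ and
$\kappa$. The lower bound $w(M_k(\tau))\ge\eta$ needed for admissibility is
automatic. So \eqref{Hstop} and \eqref{heavy} hold, and with \eqref{loc2} they give
\[
\E\int_0^1F(t,Z_t)\,\dif t\le h_0^{1/p}+C\delta\big(C_*h_0^{1/p}+\eps_*\|F\|_\infty\big)
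\quad\text{if }\|F\|_p=1 .
\]
Choose $\delta$ with $C\delta\le\frac14$. Then $\log h_0\lesssim_\kappa d$, so
$h_0^{1/p}\le2$ for $p\ge N(\kappa)d$. The same iteration gives $\mathbf P'(4,0)$,
and monotone convergence removes the boundedness of $F$. \qed

\begin{remark}\rm
The logarithm in Theorem \ref{thm:main} comes from condition {\bf(H$_1$)}.
Lemma \ref{lem:tele} controls traces, whereas \eqref{burst} is a bound in operator
norm. A burst of variance in a single direction can make these differ by a factor
$d$, so we need windows longer than the current scale by at least this factor.
The deviation of $A$ on each scale is then counted about $\log d$ times.
\end{remark}

\section{Application to the maximum principle}

In this section $A(t,x,v)$ is a Borel field of nonnegative symmetric matrices on
$\mathcal Q$. The function $u\in C(\overline{\mathcal Q})$ has continuous derivatives
$\partial_tu$, $\nabla_xu$, $\nabla_vu$ and $\nabla_v^2u$ in $\mathcal Q$. We use the
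convention $0/0=0$.

\begin{theorem}\label{thm:abp}
\begin{enumerate}[(i)]
\item If $\tr A\le\Lambda d$ and $p\ge N_0d\log(2d)$, then
\[
\sup_{\mathcal Q}u\le\sup_{\partial_k\mathcal Q}u+C\Lambda^{\frac12-\frac dp}
\Big\|\frac{(\cL u)^+}{(\det A)^{1/(2d)}}\Big\|_{L^p(\mathcal Q)},
\]
with $C$ absolute.
\item If $0<\lambda\Id\le A\le\Lambda\Id$ and $p\ge N(\Lambda/\lambda)\,d$, then
\eqref{abp} holds with constant $4(2\Lambda)^{-d/p}$.
\end{enumerate}
Consequently, for all $d\ge1$ and $\kappa\ge1$,
\[
2d+1\le p(d,\kappa)\le N(\kappa)\,d,\qquad4d\le p_*(d)\le N_0\,d\log(2d).
\]
\end{theorem}

\begin{proof}
(i) For $\rho\in(\frac12,1)$ let $\mathcal Q'=(-\rho,\rho-1)\times B_\rho\times B_\rho$.
Let $\partial_k\mathcal Q'$ be the set of points of its closure at which $t=-\rho$,
or $|v|=\rho$, or $|x|=\rho$ and $v\cdot x\le0$. Fix $\epsilon>0$. By
mollification, choose smooth fields $A_n\ge\epsilon\Id$ on $\R^{1+2d}$ with
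$\tr A_n\le(\Lambda+\epsilon)d$ and $A_n\to A+\epsilon\Id$ almost everywhere in
$\mathcal Q$. Let $\cL_n$ be the corresponding operators. For
$(t_0,x_0,v_0)\in\mathcal Q'$ solve
\[
\dif X_s=-V_s\,\dif s,\qquad\dif V_s=\sqrt{2A_n}(t_0-s,X_s,V_s)\,\dif W_s,\qquad
(X_0,V_0)=(x_0,v_0),
\]
where $W$ is a Brownian motion. The path $(t_0-s,X_s,V_s)$ leaves $\mathcal Q'$
before $s=1$. It does so through $\partial_k\mathcal Q'$, because
$\frac{\dif}{\dif s}|X_s|^2=-2V_s\cdot X_s$ is nonnegative when $|X|$ first reaches
$\rho$. The pair $(-X,V)$ is a kinetic process with covariance $2A_n$. By It\^o's
formula and Theorem \ref{thm:main},
\[
u(t_0,x_0,v_0)\le\sup_{\partial_k\mathcal Q'}u+C(\Lambda+\epsilon)^{\frac12-\frac dp}
\big\|(\cL_nu)^+/w(A_n)\big\|_{L^p(\mathcal Q')}.
\]
The functions inside the norm are uniformly bounded, because
$w(A_n)\ge\sqrt\epsilon$. They converge almost everywhere to
\[
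\frac{(\cL u-\epsilon\Delta_vu)^+}{w(A+\epsilon\Id)}
\le\frac{(\cL u)^+}{w(A)}+\sqrt\epsilon\,\sup_{\mathcal Q'}|\Delta_vu| .
\]
Let $n\to\infty$, then $\epsilon\to0$, and then $\rho\to1$.

(ii) Argue in the same way with $\lambda\Id\le A_n\le\Lambda\Id$ and $A_n\to A$
almost everywhere, and apply Theorem \ref{thm:ell} to $(2\Lambda)^{-1/2}(-X,V)$.

The upper bounds in the last assertion follow from (i) and (ii), and the lower
bounds are \eqref{lower}.
\end{proof}

\end{document}
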